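\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Hy{\mathbf{H}}
\newcommand\cP{\mathcal{P}}
\newcommand\lieg{\mathfrak{g}}
\newcommand\liek{\mathfrak{k}}
\newcommand\liep{\mathfrak{p}}
\newcommand\lieq{\mathfrak{q}}
\newcommand\lieu{\mathfrak{u}}
\newcommand\eps{\varepsilon}
\newcommand\norm[1]{\lVert #1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Lipschitz maps into symmetric spaces]{Lipschitz maps into symmetric
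spaces: the optimal extension constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simply connected symmetric space of non-positive curvature and
dimension $n$. We show that a $1$-Lipschitz map from a subset of any metric
space into $X$ extends to a $2\sqrt n$-Lipschitz map on the whole space. This
order of growth is optimal. When $X$ is of complex type (for instance, the
space of positive definite Hermitian matrices) or is a hyperbolic space of odd
dimension, we determine the best constant exactly: it is the same as for
$\R^n$. In complex type we also extend the Kadec--Snobar bound $\sqrt n$ from
normed spaces to all invariant Finsler metrics. These results sharpen a
finiteness theorem of Lang, Pavlovi\'c and Schroeder.
\end{abstract}
\maketitle

\section{Introduction}

Lang, Pavlovi\'c and Schroeder \cite{LPS} proved that Lipschitz maps into a
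homogeneous Hadamard manifold, and in particular into a symmetric space of
non-positive curvature, extend from any subset of any metric space. The
Lipschitz constant grows by a factor which depends only on the target. Here we
determine this factor up to an absolute constant for all such symmetric
spaces, and exactly for those of complex type. The method is to extend the map
first into the positive operators on a large representation of the isometry
group, where this can be done by an explicit formula, and then to project
back.

\subsection{The Lipschitz extension problem; statement of the result}

For a metric space $X$, let $e(X)$ be the infimum of the numbers $C$ with the
following property: whenever $Z$ is a subset of a metric space $Y$, every
$1$-Lipschitz map $Z\to X$ has a $C$-Lipschitz extension $Y\to X$. Spaces with
$e(X)<\infty$ are called \emph{absolute Lipschitz retracts}. McShane's theorem
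\cite{McS} says that $e(\R)=1$. For a normed space of dimension $n$, the
number $e(X)$ equals the linear projection constant \cite{Lin,Rie}, and is
therefore at most $\sqrt n$ by the theorem of Kadec and Snobar \cite{KS}. The
Euclidean value is due to Gr\"unbaum and Rutovitz \cite{Gru,Rut}:
\begin{equation}\label{eq:cn}
e(\R^n)=c_n:=n\int_{S^{n-1}}|v_1|\,dv
=\frac{2\,\Gamma(\frac n2+1)}{\sqrt\pi\,\Gamma(\frac{n+1}2)},
\end{equation}
where $dv$ is the uniform probability measure. Thus $c_2=4/\pi$, $c_3=3/2$,
and $\sqrt{2n/\pi}\le c_n\le\sqrt n$.

For curved targets the linear theory is not available. Besides \cite{LPS},
finiteness of $e(X)$ follows for many spaces from the work of Lang and
Schlichenmaier \cite{LS} on Nagata dimension, whose constants were made
explicit by Basso \cite{Bas}. Haettel \cite{Hae} showed that
$\mathrm{GL}_N(\R)/\mathrm{O}(N)$, with the Finsler metric given by the
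operator norm, is coarsely injective; this controls extensions up to an
additive error. To our knowledge, neither the growth of $e(X)$ over the
symmetric spaces, nor its value for any irreducible one of higher rank, had
been determined.

We say that a symmetric space is of \emph{complex type} if it has the form
$U_\C/U$, where $U$ is a compact connected Lie group and $U_\C$ is its
complexification. Examples are $\R^n$, the hyperbolic space $\Hy^3$, the space
$\mathrm{GL}_N(\C)/\mathrm{U}(N)$ of positive definite Hermitian matrices, and
the symmetric spaces of all complex semisimple groups.

\begin{thm}\label{thm:main}
Let $X$ be a simply connected Riemannian symmetric space of non-positive
curvature and dimension $n\ge1$. Then
\[
c_n\le e(X)\le2\sqrt n .
\]
If $X$ is of complex type, or $X=\Hy^n$ with $n$ odd, then $e(X)=c_n$.

More precisely, put $(C,D)=(c_n,n)$ in these two cases, and
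$(C,D)=(2\sqrt n,4n)$ otherwise. Let $Y$ be a metric space.
\begin{enumerate}
\item\label{it:ext} \emph{(Extension)} For every $Z\subset Y$, every
$1$-Lipschitz map $f\colon Z\to X$ has a $C$-Lipschitz extension
$F\colon Y\to X$.
\item\label{it:energy} \emph{(Energy)} If $Y$ is a connected Riemannian
manifold, of any dimension, then $F$ can be chosen so that also
$\norm{dF}_{\mathrm{HS}}^2\le D$ almost everywhere.
\item\label{it:equiv} \emph{(Equivariance)} Suppose $X$ has no Euclidean
factor. Let a countable group $\Gamma$ act isometrically on $Y$, with
$\sum_\gamma e^{-h\,d(y_0,\gamma y_0)}<\infty$ for some $y_0\in Y$ and $h>0$.
Let $\alpha\colon\Gamma\to\Isom(X)^\circ$ be a homomorphism such that, for
some $o\in X$ and $s,b\ge0$,
\[
d(o,\alpha(\gamma)o)\le s\,d(y_0,\gamma y_0)+b\qquad(\gamma\in\Gamma).
\]
Then for every $s'>s$ there is an $\alpha$-equivariant $Cs'$-Lipschitz map
$F\colon Y\to X$. If $Y$ is Riemannian, it satisfies
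$\norm{dF}^2_{\mathrm{HS}}\le Ds'^2$ almost everywhere.
\item\label{it:finsler} \emph{(Finsler metrics)} If $X=U_\C/U$ carries instead
the invariant Finsler metric given by an arbitrary $U$-invariant norm on the
tangent space, then $e(X)\le\sqrt n$.
\end{enumerate}
\end{thm}

For example, $e(\Hy^3)=3/2$. The value $D=n$ cannot be lowered, as the
identity map of $X$ shows. When $U$ is a torus, Claim \eqref{it:finsler} is
the Kadec--Snobar theorem. Claim \eqref{it:equiv} converts a bound at large
scales into a bound at all scales, and has the following consequence.

\begin{cor}\label{cor:disp}
Suppose $X$ has no Euclidean factor, and let $S=S^{-1}$ be a finite non-empty
subset of $\Isom(X)^\circ$. Then
\[
\inf_{x\in X}\max_{\gamma\in S}d(x,\gamma x)\le
C\lim_{j\to\infty}\frac1j\max_{\gamma\in S^j}d(o,\gamma o).
\]
\end{cor}

Breuillard and Fujiwara \cite{BF} compared these two quantities with an
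additional additive error.

\subsection{Sketch of the proof}

A finite-dimensional representation $V$ embeds $X$, as a totally geodesic
submanifold, in the space $\cP$ of positive definite operators on $V$. The
space $\cP$ has two useful metrics. Thompson's metric is defined by the order
relation on operators. For it, a $1$-Lipschitz map $z\mapsto A_z$ on a finite
set $Z$ has the approximate extension
\[
y\mapsto\sum_{z\in Z}e^{-d(y,z)}A_z ,
\]
which is $1$-Lipschitz and is in error by at most $\log|Z|$. This is an
operator form of McShane's formula, with weights as in the natural maps of
Besson, Courtois and Gallot \cite{BCG}. It plays the role of the coarse
injectivity in \cite{Hae}.

The Riemannian metric of $\cP$ has non-positive curvature, and so provides a
nearest-point projection back to $X$. We need a bound for this projection
which is uniform in $V$. In the statement, $\norm\cdot_r$ denotes the Schatten
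norm for the \emph{normalized} trace.

\begin{thm}\label{thm:proj}
Let $\lieq$ be a Lie triple system of Hermitian operators on $V$, and let
$\Pi\colon\cP\to\exp\lieq$ be the nearest-point projection. Let $H(t)$ be a
smooth curve in $\cP$ with $\Pi(H(0))=1$, and put
\[
T=H(0)^{-1/2}\dot H(0)H(0)^{-1/2},\qquad
B=\frac{d}{dt}\Big|_{t=0}\Pi(H(t))\in\lieq .
\]
Then $\norm B_2^2\le\norm B_1\norm T_\infty$ and $\norm B_2\le\norm T_2$.
\end{thm}

This is proved in Section \ref{sec:proj}, by averaging over the unitary
operators $H(0)^{it}$. In Section \ref{sec:ext} we take $V$ to be a sum of
irreducible representations with highest weights of size $k\to\infty$. All
three Schatten norms of an element of $\lieq$ are then of order $k$, while the
error $\log|Z|$ stays fixed and so disappears after rescaling. The limits of
the norms are moments of a measure carried by coadjoint orbits, and it remains
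to choose this measure well. The passage to large weights is the classical
limit of \cite{Sim}, and the rescaling of $\cP$ is the one used in K\"ahler
quantization \cite{CS}.

\subsection{A problem on the remaining real forms}

The method gives the exact constant when some invariant measure on the dual of
the compact Lie algebra restricts to the uniform measure on the cotangent
sphere of $X$. We do not have such a measure in general, and for the remaining
spaces we leave the exact value open. For instance, $\Hy^n$ is a $1$-Lipschitz
retract of $\Hy^{n+1}$, so for even $n$ we obtain only
$c_n\le e(\Hy^n)\le c_{n+1}$.

\begin{problem}
Does Theorem \ref{thm:main} hold with $(C,D)=(c_n,n)$ for
$\SL_N(\R)/\SO(N)$, or for every $X$?
\end{problem}

\section{Notation and Preliminaries}

\subsection{Structure theory}\label{sub:structure}

Let $U$ be a compact connected Lie group with Lie algebra $\lieu$ and Haar
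probability measure $du$. Let $g\mapsto g^*$ be the anti-holomorphic
anti-automorphism of $U_\C$ which is inversion on $U$. Let $G\subset U_\C$ be
a closed connected subgroup stable under $*$, with Lie algebra $\lieg$. Put
$K=G\cap U$ and $\liep=\lieg\cap i\lieu$. Then $G$ acts transitively on
\[
X=\exp\liep\simeq G/K
\]
by $g\cdot x=gxg^*$, with base point $o=1$.

Every space in Theorem \ref{thm:main} has such a \emph{model}, and the image
of $G$ is $\Isom(X)^\circ$ when there is no Euclidean factor
\cite[Ch.~V, VI]{Hel}. For a space of non-compact type one may take the adjoint
group of $\lieg=\liek\oplus\liep$, with $\lieu=\liek\oplus i\liep$. In complex
type we take $G=U_\C$, so that $\liep=i\lieu$.

A tangent vector to $X$ is a $G$-translate of the velocity of a curve
$\exp(t\eta)$, where $\eta\in\liep$ is unique up to $\Ad(K)$. We may therefore
evaluate $K$-invariant functions on $\liep$ at tangent vectors. We fix a
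$K$-invariant norm $\norm\cdot$ on $\liep$, and let $d$ be the resulting
length metric on $X$. Its closed balls are compact. The norm is Euclidean
except in Claim \eqref{it:finsler}.

\subsection{Positive operators}

Let $V$ be a finite-dimensional complex Hilbert space, and let $\cP$ be the
set of positive definite operators on it. Put
\[
\tau=\frac{\tr}{\dim V},\qquad \norm A_1=\tau(|A|),\qquad
\norm A_2^2=\tau(A^*A),
\]
and write $\norm A_\infty$ for the operator norm. The \emph{velocity} of a
curve $H(t)$ in $\cP$ is the Hermitian operator $T=H^{-1/2}\dot HH^{-1/2}$.
Replacing $H(t)$ by $gH(t)g^*$, with $g\in\mathrm{GL}(V)$, conjugates $T$ by a
unitary operator.

\begin{fact}\label{fact:P}
(The two metrics)
\begin{enumerate}
\item \cite{Nus} The length metric on $\cP$ defined by $\norm T_\infty$ is
Thompson's metric
\[
d_\infty(A,A')=\min\{t\ge0\mid e^{-t}A\le A'\le e^tA\}.
\]
\item \cite{Mos,Hel} The norm $\norm T_2$ makes $\cP$ a Hadamard manifold. Let
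$\lieq$ be a real space of Hermitian operators with
$[\lieq,[\lieq,\lieq]]\subset\lieq$, that is, a Lie triple system. Then
$\exp\lieq$ is a complete totally geodesic submanifold, preserved by the
isometries $H\mapsto e^AHe^A$ for $A\in\lieq$. The nearest-point projection
$\Pi$ onto it is smooth, and $\Pi^{-1}(1)=\exp\lieq^\perp$, the complement
being taken among the Hermitian operators.
\end{enumerate}
\end{fact}

\subsection{Representation theory}

A finite-dimensional unitary representation $(\rho,V)$ of $U$ extends
holomorphically to $U_\C$, and $\rho(g^*)=\rho(g)^*$. We also write $\rho$ for
its differential. If this is injective on $\liep$, then $\rho$ restricts to a
$G$-equivariant diffeomorphism of $X$ onto $\exp\lieq\subset\cP$, where
$\lieq=\rho(\liep)$ is a Lie triple system.

Fix a maximal torus of $U$ and a system of positive roots. We regard weights
as elements of the real dual $(i\lieu)^*$ which vanish on the root spaces. The
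following statements are standard highest weight theory.

\begin{fact}\label{fact:rep}
(Highest weights)
\begin{enumerate}
\item Each $U$-orbit in $(i\lieu)^*$ meets the closed dominant chamber in one
point. The positive rational multiples of dominant integral weights are dense
in this chamber.
\item Let $(\rho_\mu,V_\mu)$ be irreducible with highest weight $\mu$ and unit
highest weight vector $v$. For $\xi\in i\lieu$,
\[
\langle\rho_\mu(\xi)v,v\rangle=\mu(\xi),\qquad
\norm{\rho_\mu(\xi)}_\infty=\max_{u\in U}|\mu(\Ad(u)\xi)|.
\]
\item For $l\ge1$, the vector $v^{\otimes l}$ is a highest weight vector
generating a copy of $V_{l\mu}$ in $V_\mu^{\otimes l}$.
\end{enumerate}
\end{fact}

The formula for the norm is obtained by conjugating $\xi$, and then $-\xi$, to
a dominant element, for which $v$ is a top eigenvector.

\section{Bounds on the nearest-point projection}\label{sec:proj}

The following Lemma is a form of the logarithmic--geometric mean inequality of
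Hiai and Kosaki \cite{HK}; see also \cite{Bha}.

\begin{lem}\label{lem:schur}
Let $L$ be a diagonal matrix with real entries $\ell_a$, and put
$s_{ab}=(\ell_a-\ell_b)/2$. Given a matrix $T$, define $T'$ by
\[
T'_{ab}=\frac{s_{ab}}{\sinh s_{ab}}\,T_{ab},
\]
the factor being $1$ when $s_{ab}=0$. Then $\norm{T'}_r\le\norm T_r$ for
$r=2,\infty$.
\end{lem}

\begin{proof}
The probability measure $d\omega(t)=\frac\pi2\cosh^{-2}(\pi t)\,dt$ on $\R$
has Fourier transform $\int e^{2ist}d\omega(t)=s/\sinh s$. Hence
\[
T'=\int_\R e^{itL}\,T\,e^{-itL}\,d\omega(t)
\]
is an average of unitary conjugates of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Write $\Pi(H(t))=e^{A(t)}$ with $A(t)\in\lieq$, so that $A(0)=0$ and
$\dot A(0)=B$. The map $\Pi$ commutes with every isometry preserving
$\exp\lieq$, so it sends $e^{-A(t)/2}H(t)e^{-A(t)/2}$ to $1$. By Fact
\ref{fact:P}(2), there is a smooth curve $L(t)\in\lieq^\perp$ with
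\[
H(t)=e^{A(t)/2}e^{L(t)}e^{A(t)/2}.
\]
Choose an orthonormal basis in which $L=L(0)$ is diagonal, and use the
notation of the Lemma. Differentiation at $t=0$ gives
\[
\dot H_{ab}=\frac{e^{\ell_a}+e^{\ell_b}}2\,B_{ab}
+\frac{e^{\ell_a}-e^{\ell_b}}{\ell_a-\ell_b}\,\dot L_{ab},
\]
where the last quotient is $e^{\ell_a}$ if $\ell_a=\ell_b$. Since
$T_{ab}=e^{-(\ell_a+\ell_b)/2}\dot H_{ab}$, we get
\[
T'_{ab}=s_{ab}\coth(s_{ab})\,B_{ab}+\dot L_{ab}.
\]
Now $\tau(B\dot L)=0$, because $B\in\lieq$ and $\dot L\in\lieq^\perp$. As
$s\coth s\ge1$ for all real $s$,
\[
\norm B_2^2\le\frac1{\dim V}\sum_{a,b}s_{ab}\coth(s_{ab})\,|B_{ab}|^2
=\tau(BT').
\]
The right side is at most $\norm B_1\norm{T'}_\infty$, and also at most
$\norm B_2\norm{T'}_2$. Lemma \ref{lem:schur} gives both claims.
\end{proof}

\subsection{Example: $\SL_2(\C)$}

Take $U=\SU(2)$ and $G=\SL_2(\C)$, so that $X=\Hy^3$ and $\liep$ consists of
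the traceless Hermitian matrices. Normalize the metric so that $\xi\in\liep$
has eigenvalues $\pm\norm\xi$. On $V=\mathrm{Sym}^k\C^2$, the operator
$\rho(\xi)$ has eigenvalues $(k-2j)\norm\xi$ for $0\le j\le k$. For odd $k$
this gives
\[
\norm{\rho(\xi)}_\infty=k\norm\xi,\qquad
\norm{\rho(\xi)}_1=\frac{k+1}2\norm\xi,\qquad
\norm{\rho(\xi)}_2^2=\frac{k(k+2)}3\norm\xi^2 .
\]
Thus $\rho\colon X\to(\cP,d_\infty)$ is $k$-Lipschitz. By Theorem
\ref{thm:proj}, its left inverse $\rho^{-1}\circ\Pi$ has Lipschitz constant at
most $\frac{3(k+1)}{2k(k+2)}$. The product of these constants increases to
$3/2=c_3$. The Euclidean value appears because the eigenvalues become
uniformly distributed in an interval, as is a coordinate of a random point of
$S^2$.

\section{The extension}\label{sec:ext}

We now prove Theorem \ref{thm:main}. Until Section \ref{sub:measures}, the
model of $X$ and the norm on $\liep$ are arbitrary.

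\subsection{The basic construction}\label{sub:basic}

\begin{defn}
Let $\nu$ be a compactly supported $U$-invariant probability measure on
$(i\lieu)^*$. For $\xi\in\liep$ put
\[
m(\xi)=\int|\varphi(\xi)|\,d\nu(\varphi),\qquad
Q(\xi)=\int\varphi(\xi)^2\,d\nu(\varphi).
\]
We call $\nu$ \emph{admissible} if $Q$ is positive definite on $\liep$, and
$|\varphi(\xi)|\le\norm\xi$ for all $\xi\in\liep$ and all $\varphi$ in the
support of $\nu$. In this case we set
\[
C(\nu)=\sup_{0\ne\xi\in\liep}\frac{\norm\xi\,m(\xi)}{Q(\xi)} .
\]
\end{defn}

Since $m^2\le Q$, we have
\begin{equation}\label{eq:CS}
Q(\xi)\ge\norm\xi^2/D\ \text{ for all }\xi\in\liep
\quad\Longrightarrow\quad C(\nu)\le\sqrt D .
\end{equation}
Fix an admissible measure $\nu$. We first approximate it by representations.

\begin{lem}\label{lem:quant}
Let $\eps>0$. For arbitrarily large $k$ there is a finite-dimensional unitary
representation $\rho$ of $U$ such that, for all $\xi\in\liep$,
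\[
\norm{\rho(\xi)}_\infty\le k\norm\xi,\qquad
\norm{\rho(\xi)}_1\le(1+\eps)k\,m(\xi),\qquad
\norm{\rho(\xi)}_2^2\ge\frac{k^2Q(\xi)}{1+\eps}.
\]
\end{lem}

\begin{proof}
For $\lambda\in(i\lieu)^*$, let $m_\lambda$ and $Q_\lambda$ be the moments of
the invariant probability measure on the orbit of $\lambda$.

Consider first a dominant integral weight $\mu$, with $v$ as in Fact
\ref{fact:rep}, and put $w=v^{\otimes l}\in V_{l\mu}$. For $\eta\in i\lieu$,
\[
\norm{\rho_{l\mu}(\eta)w}^2=l(l-1)\mu(\eta)^2+l\norm{\rho_\mu(\eta)v}^2 .
\]
Since $|\mu(\eta)|\le\norm{\rho_\mu(\eta)v}$, it follows that
\begin{equation}\label{eq:coherent}
l|\mu(\eta)|\le\norm{\rho_{l\mu}(\eta)w}
\le l|\mu(\eta)|+\sqrt l\,\norm{\rho_\mu(\eta)}_\infty .
\end{equation}
By Schur's Lemma, $\tau(A)=\int_U\langle Auw,uw\rangle\,du$ for every operator
$A$ on $V_{l\mu}$. For Hermitian $A$ this gives
\[
\norm A_2^2=\int_U\norm{Auw}^2du,\qquad
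\norm A_1\le\int_U\norm{Auw}\,du .
\]
Take $A=\rho_{l\mu}(\xi)$ and apply \eqref{eq:coherent} with
$\eta=\Ad(u^{-1})\xi$. We obtain
\begin{equation}\label{eq:irred}
\norm{\rho_{l\mu}(\xi)}_2^2\ge l^2Q_\mu(\xi),\qquad
\norm{\rho_{l\mu}(\xi)}_1\le l\,m_\mu(\xi)+O_\mu(\sqrt l\,\norm\xi).
\end{equation}

By Fact \ref{fact:rep}(1), the measure $\nu$ is an average of orbital measures
with respect to a compactly supported probability measure on the dominant
chamber. Dilate the latter by a factor slightly less than $1$. Then
approximate it weakly by the uniform measure on a finite list
$\lambda_1,\dots,\lambda_J$ of rational dominant weights close to its support,
with repetitions allowed. Because of the dilation, we can arrange that
\begin{equation}\label{eq:sup}
|\lambda_j(\Ad(u)\xi)|\le\norm\xi\qquad(u\in U,\ \xi\in\liep).
\end{equation}
The functions $m_\lambda(\xi)$ and $Q_\lambda(\xi)$ are continuous in
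$(\lambda,\xi)$, and $m$ and $Q$ are bounded away from zero on the unit sphere
of $\liep$. So we can also arrange that, on $\liep$,
\begin{equation}\label{eq:moments}
\frac1J\sum_jm_{\lambda_j}\le\Big(1+\frac\eps2\Big)m,\qquad
\frac1J\sum_jQ_{\lambda_j}\ge\frac Q{1+\eps}.
\end{equation}

Choose $k_1\ge1$ such that all $\mu_j=k_1\lambda_j$ are integral, and let
$k=lk_1$. Let $\rho$ be a direct sum of $J$ blocks of equal dimension, the
$j$-th being a multiple of $\rho_{l\mu_j}$. Its normalized trace is the
average of those of the blocks. The first inequality of the Lemma follows from
\eqref{eq:sup} and Fact \ref{fact:rep}(2). For large $l$, the other two follow
from \eqref{eq:irred} and \eqref{eq:moments}.
\end{proof}

Such a representation is injective on $\liep$. Let $\Pi$ be the projection
onto $\rho(X)$, and put
\[
P=\rho^{-1}\circ\Pi\colon\cP\to X .
\]
This map is smooth and $G$-equivariant, and $P(\rho(x))=x$.

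\begin{cor}\label{cor:maps}
With respect to Thompson's metric, $\rho\colon X\to\cP$ is $k$-Lipschitz and
$P$ is $(1+\eps)^2C(\nu)/k$-Lipschitz. If a curve in $\cP$ has velocity $T$
and its image under $P$ has velocity $\eta$, then
\begin{equation}\label{eq:Q}
Q(\eta)\le(1+\eps)k^{-2}\norm T_2^2 .
\end{equation}
\end{cor}

\begin{proof}
Both metrics are length metrics, so it is enough to compare velocities. By
equivariance we may work over the base point. The claim about $\rho$ is then
the first inequality of Lemma \ref{lem:quant}. Theorem \ref{thm:proj}, with
$B=\rho(\eta)$, and the other two inequalities give \eqref{eq:Q} and
\[
\frac{k^2Q(\eta)}{1+\eps}\le(1+\eps)k\,m(\eta)\norm T_\infty .
\]
If $\eta\neq0$, multiply by $\norm\eta/Q(\eta)$ to obtain
$\norm\eta\le(1+\eps)^2C(\nu)\norm T_\infty/k$.
\end{proof}

\begin{prop}\label{prop:ext}
For every metric space $Y$ and every $Z\subset Y$, each $1$-Lipschitz map
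$f\colon Z\to X$ has a $C(\nu)$-Lipschitz extension $F\colon Y\to X$.
\end{prop}

\begin{proof}
We may assume that $Z$ contains a point $z_0$. Let $S\subset Z$ be a finite
set containing $z_0$, and let $0<\eps\le1$. Choose $k$ and $\rho$ by Lemma
\ref{lem:quant}, with $k$ so large that $4C(\nu)\log|S|\le\eps k$. Put
$A_z=\rho(f(z))$ and define
\begin{equation}\label{eq:H}
H(y)=\sum_{z\in S}e^{-k\,d(y,z)}A_z\in\cP,\qquad F_{S,\eps}=P\circ H .
\end{equation}
The triangle inequality gives $H(y')\le e^{k\,d(y,y')}H(y)$ for all $y,y'$. So
$H$ is $k$-Lipschitz for $d_\infty$, and $F_{S,\eps}$ is
$(1+\eps)^2C(\nu)$-Lipschitz.

Since $\rho\circ f$ is $k$-Lipschitz, we have
$e^{-k\,d(z,z')}A_{z'}\le A_z$ for $z,z'\in S$. Consequently
\[
A_z\le H(z)\le|S|\,A_z\qquad(z\in S).
\]
Thus $d_\infty(H(z),A_z)\le\log|S|$. Applying $P$, we find
\[
d(F_{S,\eps}(z),f(z))\le4C(\nu)\frac{\log|S|}k\le\eps\qquad(z\in S).
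\]

In particular, $F_{S,\eps}(y)$ lies in the closed ball of radius
$1+4C(\nu)d(y,z_0)$ about $f(z_0)$, which is compact. Direct the pairs
$(S,\eps)$ by increasing $S$ and decreasing $\eps$. By Tychonoff's theorem, a
subnet of $(F_{S,\eps})$ converges pointwise. Its limit $F$ is
$C(\nu)$-Lipschitz and agrees with $f$ on $Z$.
\end{proof}

\subsection{Energy; equivariance}

For a Lipschitz map $F$ from a Riemannian manifold to $X$, put
$\mathcal E(F)=\sum_iQ(\partial_iF)$, where $\partial_i$ runs over an
orthonormal basis of the tangent space. This function is defined almost
everywhere.

\begin{prop}\label{prop:energy}
If $Y$ is a connected Riemannian manifold, then the map constructed in
Proposition \ref{prop:ext} satisfies $\mathcal E(F)\le1$ almost everywhere.
\end{prop}

\begin{proof}
Consider first the map \eqref{eq:H}. At almost every $y$, all the functions
$d(\cdot,z)$ with $z\in S$ are differentiable. Their derivatives
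$a_{iz}=\partial_id(y,z)$ satisfy $\sum_ia_{iz}^2\le1$. The operators
\[
E_z=e^{-k\,d(y,z)}H(y)^{-1/2}A_zH(y)^{-1/2}
\]
are positive and sum to $1$, and the velocity of $H$ in the $i$-th direction
is $T_i=-k\sum_za_{iz}E_z$. The numbers $\tau(E_zE_{z'})$ are non-negative and
symmetric in $z,z'$. Therefore
\[
\norm{T_i}_2^2
\le k^2\sum_{z,z'}\frac{a_{iz}^2+a_{iz'}^2}2\,\tau(E_zE_{z'})
=k^2\sum_za_{iz}^2\,\tau(E_z).
\]
Summing over $i$ gives $\sum_i\norm{T_i}_2^2\le k^2$. By \eqref{eq:Q},
$\mathcal E(F_{S,\eps})\le1+\eps$.

For uniformly Lipschitz maps on $Y$, pointwise convergence is the same as
locally uniform convergence, which is metrizable. So $F$ is the locally
uniform limit of a sequence $F_j=F_{S_j,\eps_j}$ with $\eps_j\to0$. In local
coordinates the derivatives of $F_j$ converge weakly, while the coefficients
of the positive quadratic form $\mathcal E$ converge uniformly. Hence
\[
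\int\psi\,\mathcal E(F)\le\liminf_j\int\psi\,\mathcal E(F_j)\le\int\psi
\]
for every non-negative $\psi\in C_c(Y)$, which proves the claim.
\end{proof}

\begin{prop}\label{prop:equiv}
Under the hypotheses of Claim \eqref{it:equiv}, there is an
$\alpha$-equivariant $C(\nu)s'$-Lipschitz map $F\colon Y\to X$. If $Y$ is
Riemannian, it satisfies $\mathcal E(F)\le s'^2$ almost everywhere.
\end{prop}

\begin{proof}
Multiplying the metric of $Y$ by a number strictly between $s$ and $s'$, we
may assume that $s<1<s'$. After increasing $b$, we may assume that $o$ is the
base point of the model. Choose $\eps>0$ with $(1+\eps)^2\le s'$. Choose $k$
and $\rho$ by Lemma \ref{lem:quant}, with $k(1-s)\ge h$. Put
\[
H(y)=\sum_{\gamma\in\Gamma}e^{-k\,d(y,\gamma y_0)}\rho(\alpha(\gamma)o),
\qquad F=P\circ H .
\]
By Corollary \ref{cor:maps}, the term indexed by $\gamma$ has operator norm at
most
\[
e^{k(b+d(y,y_0))}\,e^{-k(1-s)d(y_0,\gamma y_0)} .
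\]
So the series converges. On each bounded set, the Lipschitz constants of its
terms are summable as well.

If $g\in G$ induces the isometry $\alpha(\gamma)$, then
$H(\gamma y)=\rho(g)H(y)\rho(g)^*$. Hence $F$ is equivariant. As before, $H$
is $k$-Lipschitz for $d_\infty$, so $F$ is $(1+\eps)^2C(\nu)$-Lipschitz. If
$Y$ is Riemannian, the series may be differentiated term by term almost
everywhere. The computation in Proposition \ref{prop:energy} then gives
$\mathcal E(F)\le1+\eps$.
\end{proof}

\subsection{The choice of measure}\label{sub:measures}

By the last three Propositions, Claims \eqref{it:ext}--\eqref{it:equiv} follow
once we find a model and an admissible measure with $C(\nu)\le C$ and
$Q(\xi)\ge\norm\xi^2/D$.

\begin{lem}
If $X$ is Riemannian of complex type, or $X=\Hy^n$ with $n$ odd, there is an
admissible $\nu$ with $C(\nu)=c_n$ and $Q(\xi)=\norm\xi^2/n$.
\end{lem}

\begin{proof}
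It suffices to find a compactly supported $U$-invariant $\nu$ whose image
under restriction to $\liep$ is the uniform measure on the unit sphere of
$\liep^*$. Indeed, we then have $Q(\xi)=\norm\xi^2/n$ and
$m(\xi)=c_n\norm\xi/n$, by \eqref{eq:cn}.

In complex type, $\liep=i\lieu$ and the norm is $U$-invariant, so the uniform
measure itself will do.

For $\Hy^n$ with $n\ge3$ odd, take $U=\SO(n+1)$, acting on
$\R e_0\oplus\R^n$. Then $\liep$ consists of the matrices
$\xi_v=i(ve_0^t-e_0v^t)$ with $v\in\R^n$. After scaling the metric, which does
not affect the Theorem, $\norm{\xi_v}=|v|$. Since $n+1$ is even, $\R^{n+1}$
has an orthogonal complex structure. Let $I$ be a Haar-random conjugate of it,
and let $\nu$ be the law of the functional
\[
\varphi_I(iM)=\tfrac12\tr(I^tM)\qquad(M\in\lieu).
\]
Then $\varphi_I(\xi_v)=\langle Ie_0,v\rangle$. The vector $Ie_0$ is a unit
vector orthogonal to $e_0$, and its law is invariant under $\SO(n)$. It is
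therefore uniformly distributed on $S^{n-1}$.
\end{proof}

\begin{lem}
Every Riemannian $X$ has a model and an admissible measure with
$Q(\xi)\ge\norm\xi^2/(4n)$, and hence with $C(\nu)\le2\sqrt n$.
\end{lem}

\begin{proof}
The last assertion is \eqref{eq:CS}. Suppose that $X=\prod X_j$, and that
measures $\nu_j$ have been found for the factors, of dimensions $n_j$. Take
the product of the models and $\nu=\sum_j(n_j/n)\nu_j$, each functional being
extended by zero to the other factors. This measure is admissible, and
\[
Q(\xi)\ge\sum_j\frac{n_j}n\cdot\frac{\norm{\xi_j}^2}{4n_j}
=\frac{\norm\xi^2}{4n}.
\]
Euclidean factors are of complex type. So we may assume that $\lieg$ is
simple, and scale the metric as we please.

Suppose first that $\dim\lieg\le4n$. Take $\lieu=\liek\oplus i\liep$. The
Killing form is a $U$-invariant inner product on $i\lieu$ which extends the
metric on $\liep$. The uniform measure on the dual unit sphere is admissible,
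and $Q(\xi)=\norm\xi^2/\dim\lieg$.

By Cartan's classification \cite[Ch.~X]{Hel}, the ratio $\dim\lieg/n$ is at
most $2$ for the complex groups, for $\SL_N(\R)$ and for $\Sp_{2N}(\R)$. It is
at most $3$ for $\SU^*(2N)$ and $\SO^*(2N)$, and at most $52/16$ for the
exceptional real forms. There remain $\SO(p,q)^\circ$, $\SU(p,q)$ and
$\Sp(p,q)$ with $p\le q$, for which $n=pq$, $2pq$ and $4pq$ respectively.

Embed these groups in $\SL_N(\C)$ in the standard way, and take $U=\SU(N)$ and
$\norm\xi^2=\tr\xi^2$. The elements of $\liep$ are block off-diagonal
Hermitian matrices of rank at most $R$. Here $(N,R)=(p+q,2p)$ for the first
two families, and $(N,R)=(2p+2q,4p)$ for the third. In every case $RN\le4n$.

Let $\Sigma$ be a diagonal matrix with entries $\pm1$ and $|\tr\Sigma|\le1$.
Let $\nu$ be the law, for Haar-random $u\in U$, of
\[
\varphi_u(\xi)=R^{-1/2}\tr(u\Sigma u^{-1}\xi).
\]
For $\xi\in\liep$, the bound on the rank gives
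$|\varphi_u(\xi)|\le R^{-1/2}\tr|\xi|\le\norm\xi$. The traceless part
$\Sigma_0$ of $\Sigma$ satisfies $\tr\Sigma_0^2\ge N-1/N$. As $\SU(N)$ acts
irreducibly on the traceless Hermitian matrices,
\[
Q(\xi)=\frac{\tr\Sigma_0^2}{R(N^2-1)}\norm\xi^2
\ge\frac{\norm\xi^2}{RN}\ge\frac{\norm\xi^2}{4n}.\qedhere
\]
\end{proof}

Claims \eqref{it:ext}--\eqref{it:equiv} are now proved. For Claim
\eqref{it:finsler}, let $\norm\cdot$ be any $U$-invariant norm on
$\liep=i\lieu$. Let $|\cdot|\ge\norm\cdot$ be the Euclidean norm given by the
ellipsoid of maximal volume in its unit ball. John's theorem \cite{Joh}
provides functionals $\varphi_j$ of dual norm one, and weights $w_j\ge0$ with
sum one, such that
\[
\sum_jw_j\varphi_j(\xi)^2=\frac{|\xi|^2}n\ge\frac{\norm\xi^2}n .
\]
The average over $U$ of the measure $\sum_jw_j\delta_{\varphi_j}$ is
admissible, with $Q(\xi)\ge\norm\xi^2/n$. Proposition \ref{prop:ext} and
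\eqref{eq:CS} give $e(X)\le\sqrt n$.

\begin{proof}[Proof of Corollary \ref{cor:disp}]
The limit in the statement exists by subadditivity; call it $\ell$. Let
$Y=\Gamma$ be the group generated by $S$, with its word metric, and let
$y_0=1$. The hypotheses of Claim \eqref{it:equiv} hold for every $s>\ell$. The
point $x=F(1)$ then satisfies $d(x,\gamma x)\le Cs'$ for all $\gamma\in S$.
Let $s$ and $s'$ decrease to $\ell$.
\end{proof}

\subsection{The lower bound}

In view of \eqref{eq:cn}, the following Lemma completes the proof of Theorem
\ref{thm:main}.

\begin{lem}
If $X$ is a Hadamard manifold of dimension $n$, then $e(X)\ge e(\R^n)$.
\end{lem}

\begin{proof}
Let $C'>e(X)$, and identify $\R^n$ with a tangent space $T_oX$. Let
$f\colon Z\to\R^n$ be $1$-Lipschitz, and suppose first that $Z\subset Y$ is
finite. As $t\to0^+$, the map $\exp_o(tf)$ has Lipschitz constant at most
$t(1+o(1))$. For small $t$ it therefore has a $C't$-Lipschitz extension
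$F_t\colon Y\to X$. In non-positive curvature $\exp_o^{-1}$ is $1$-Lipschitz,
so $t^{-1}\exp_o^{-1}\circ F_t$ is a $C'$-Lipschitz extension of $f$. For
general $Z$, take a pointwise limit over its finite subsets, as in Proposition
\ref{prop:ext}. Hence $e(\R^n)\le C'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bas} G.~Basso, \emph{Lipschitz extension theorems with explicit
constants}, Anal. Geom. Metr. Spaces \textbf{12} (2024).

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et
rigidit\'es des espaces localement sym\'etriques de courbure strictement
n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{Bha} R.~Bhatia, \emph{On the exponential metric increasing property},
Linear Algebra Appl. \textbf{375} (2003), 211--220.

\bibitem{BF} E.~Breuillard and K.~Fujiwara, \emph{On the joint spectral radius
for isometries of non-positively curved spaces and uniform growth}, Ann. Inst.
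Fourier \textbf{71} (2021), 317--391.

\bibitem{CS} X.~Chen and S.~Sun, \emph{Space of K\"ahler metrics (V): K\"ahler
quantization}, in: Metric and Differential Geometry, Progr. Math.
\textbf{297}, Birkh\"auser, 2012, 19--41.

\bibitem{Gru} B.~Gr\"unbaum, \emph{Projection constants}, Trans. Amer. Math.
Soc. \textbf{95} (1960), 451--465.

\bibitem{Hae} T.~Haettel, \emph{Injective metrics on buildings and symmetric
spaces}, Bull. Lond. Math. Soc. \textbf{54} (2022), 2297--2313.

\bibitem{Hel} S.~Helgason, \emph{Differential Geometry, Lie Groups, and
Symmetric Spaces}, Academic Press, 1978.

\bibitem{HK} F.~Hiai and H.~Kosaki, \emph{Means for matrices and comparison of
their norms}, Indiana Univ. Math. J. \textbf{48} (1999), 899--936.

\bibitem{Joh} F.~John, \emph{Extremum problems with inequalities as subsidiary
conditions}, in: Studies and Essays Presented to R.~Courant, Interscience,
1948, 187--204.

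\bibitem{KS} M.~I.~Kadec and M.~G.~Snobar, \emph{Certain functionals on the
Minkowski compactum}, Mat. Zametki \textbf{10} (1971), 453--457.

\bibitem{LPS} U.~Lang, B.~Pavlovi\'c and V.~Schroeder, \emph{Extensions of
Lipschitz maps into Hadamard spaces}, Geom. Funct. Anal. \textbf{10} (2000),
1527--1553.

\bibitem{LS} U.~Lang and T.~Schlichenmaier, \emph{Nagata dimension,
quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not.
(2005), 3625--3655.

\bibitem{Lin} J.~Lindenstrauss, \emph{On nonlinear projections in Banach
spaces}, Michigan Math. J. \textbf{11} (1964), 263--287.

\bibitem{McS} E.~J.~McShane, \emph{Extension of range of functions}, Bull.
Amer. Math. Soc. \textbf{40} (1934), 837--842.

\bibitem{Mos} G.~D.~Mostow, \emph{Some new decomposition theorems for
semi-simple groups}, Mem. Amer. Math. Soc. \textbf{14} (1955), 31--54.

\bibitem{Nus} R.~D.~Nussbaum, \emph{Finsler structures for the part metric and
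Hilbert's projective metric and applications to ordinary differential
equations}, Differential Integral Equations \textbf{7} (1994), 1649--1707.

\bibitem{Rie} M.~A.~Rieffel, \emph{Lipschitz extension constants equal
projection constants}, Contemp. Math. \textbf{414} (2006), 147--162.

\bibitem{Rut} D.~Rutovitz, \emph{Some parameters associated with
finite-dimensional Banach spaces}, J. London Math. Soc. \textbf{40} (1965),
241--255.

\bibitem{Sim} B.~Simon, \emph{The classical limit of quantum partition
functions}, Comm. Math. Phys. \textbf{71} (1980), 247--276.

\end{thebibliography}

\end{document}
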